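\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{construction}[theorem]{Construction}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\renewcommand{\S}{\mathcal{S}}
\newcommand{\ba}{\mathbf{a}}
\newcommand{\bb}{\mathbf{b}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\Im}{\operatorname{Im}}

\title{Linear pencils and the smallest party in Tsirelson's problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

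\begin{document}

\begin{abstract}
We determine how small one party can be in a counterexample to Tsirelson's problem. For a fixed measurement scenario of the first party, the quantum approximate and quantum commuting correlations agree against every second party if and only if the scenario consists of a single measurement or of two binary measurements. In particular, the two models differ when one party has only three binary measurements. Behind this failure is a triple of projections in a II$_1$ factor for which no sequence of matrices reproduces the spectral distributions of all real linear combinations. We prove that no such obstruction exists for two self-adjoint operators. This extends the Helton--Vinnikov theorem to tracial von Neumann algebras, and it strengthens the theorem that Horn's inequalities hold in every finite factor.
\end{abstract}

\maketitle

\section{Introduction}

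Finite-dimensional operator systems can detect deep properties of the C*-algebras they generate. A well-known instance is Tsirelson's problem, which asks whether quantum commuting correlations are limits of finite-dimensional ones. In the tensor theory of Kavruk, Paulsen, Todorov and Tomforde \cite{KPTT}, it compares the states on the minimal and commuting tensor products of two finite-dimensional operator systems. It is equivalent to Connes' embedding problem \cite{Fritz,Junge,Ozawa}. Both problems were answered negatively by Ji, Natarajan, Vidick, Wright and Yuen \cite{MIP}, and an explicit separating game was recently given by Gao, Yu and Zhi \cite{GYZ}.

It is much less clear where the failure begins. Dor-On and Russell \cite{DR}, who describe the commuting tensor norm by a factorization formula, draw attention to how little is known for small numbers of measurements. The least number of binary questions in a synchronous counterexample is studied in \cite{Sep}. By a theorem of Russell \cite{Russell}, that number is greater than three.

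In this paper we fix one party, Alice, and ask when \emph{some} second party, Bob, can distinguish the two models. If Alice has a single measurement or two binary measurements, her C*-algebra is nuclear and no Bob can do so. Fritz \cite{Fritz} showed that in all other cases a \emph{matrix-valued} version of the problem is as hard as Connes' problem. That version supplies an additional trusted quantum system, and so does not produce a Bell inequality. Theorem \ref{t:main} shows that no trusted system is needed: the nuclear cases are the only ones in which the models always agree. In particular, there is an integer $N$ such that
\[
C_{qa}(2^3,2^N)\neq C_{qc}(2^3,2^N),
\]
where $2^n$ stands for $n$ binary measurements. The number three is optimal, and is below what any synchronous counterexample can achieve.

The proof rests on a question of independent interest. Given self-adjoint elements $x_1,\dots,x_d$ of a tracial von Neumann algebra, can matrices reproduce the spectral distributions of all the elements $t_1x_1+\dots+t_dx_d$ at once? Bercovici, Collins, Dykema, Li and Timotin \cite{BCDLT} proved that there is no obstruction if one looks only at $x_1$, $x_2$ and $x_1+x_2$. Collins and Dykema \cite{CD} proved that the question becomes equivalent to Connes' problem if the $t_i$ may be matrices. We locate the exact threshold for scalar coefficients. Theorem \ref{t:three} shows that the answer is negative for $d=3$, even for three projections. Theorem \ref{t:two} shows that it is positive for $d=2$. The latter result is a von Neumann algebra form of the Lax conjecture, proved for polynomials by Helton and Vinnikov \cite{HV,LPR}. It gives a new proof of the Horn inequalities in finite factors, by complex analysis instead of Schubert calculus.

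The two results together also settle a question on the corners of synchronous correlations considered in \cite{DR}. Theorems \ref{t:main} and \ref{t:corner} determine exactly which scenarios for Alice admit a corner outside $C_{qa}$ when Bob's measurements are binary. One non-nuclear scenario, with two and three outcomes, admits none. Our arguments give no explicit value of $N$, and they do not decide the scenario with three binary measurements on both sides.

The paper is organized as follows. Section \ref{s:prelim} fixes notation and states the results we quote. Sections \ref{s:three} and \ref{s:two} treat pencils of three and of two operators. Section \ref{s:pvm} classifies the pencils spanned by projection-valued measures. Section \ref{s:app} contains the applications to correlations and to tensor products of operator systems.

\section{Preliminaries}\label{s:prelim}

A \textit{tracial algebra} $(\M,\tau)$ is a von Neumann algebra with a faithful normal tracial state, and $\|x\|_2=\tau(x^*x)^{1/2}$. Corners $p\M p$ carry the normalized trace. We call $\M$ \textit{embeddable} if each finitely generated subalgebra has a trace-preserving embedding into the ultrapower $\mathcal R^\omega$ of the hyperfinite II$_1$ factor. Type I algebras are embeddable. Embeddability passes to subalgebras, corners, direct sums and tracial ultraproducts. We write PVM and POVM for finite projection-valued and positive operator-valued measures, and we allow zero elements.

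A \textit{scenario} is an unordered list $\ba=(k_1,\dots,k_n)$ of integers $k_x\geq2$, and $k^N$ denotes the list with $N$ entries equal to $k$. A family of PVMs $\{E_{x,a}\}_{a=1}^{k_x}$, $1\le x\le n$, is said to have \textit{type} $\ba$. Let
\[
\A_\ba=\bC^{k_1}*_1\cdots*_1\bC^{k_n}
\]
be the universal C*-algebra of such a family $\{e_{x,a}\}$, and let $\S_\ba$ be the operator system spanned by the $e_{x,a}$. The sets $C_{qa}(\ba,\bb)$ and $C_{qc}(\ba,\bb)$ consist of the arrays $\varphi(e_{x,a}\otimes e_{y,b})$, where $\varphi$ is a state on $\A_\ba\otimes_{min}\A_\bb$ or on $\A_\ba\otimes_{max}\A_\bb$, respectively \cite{Fritz,Junge}. Equivalently, $\varphi$ is a state on $\S_\ba\otimes_{min}\S_\bb$ or on $\S_\ba\otimes_c\S_\bb$ \cite{PT}.

We write $C^{sc}(\ba,\bb)$ for the set of arrays $\tau(E_{x,a}F_{y,b})$, where $\{E_{x,a}\}$ and $\{F_{y,b}\}$ are PVMs of types $\ba$ and $\bb$ in one tracial algebra. The two families need not commute. By \cite{PSSTW}, these arrays are the \textit{corners} of synchronous quantum commuting correlations. Letting the $E_{x,a}$ act on the left of $L^2(\M)$ and the $F_{y,b}$ on the right shows that $C^{sc}\subseteq C_{qc}$. If $\M$ is embeddable, then the array lies in $C_{qa}$.

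We use the failure of Connes' problem only in the following form; see \cite{MIP} and \cite[Theorem 3.6 and Corollary 3.8]{KPS}.

\begin{theorem}[Ji--Natarajan--Vidick--Wright--Yuen]\label{t:mip}
There is a finite family of PVMs $\{P_{x,a}\}$ in a tracial algebra $(\N_0,\tau_0)$ such that no family of PVMs in an embeddable algebra has the same second moments $\tau_0(P_{x,a}P_{y,b})$.
\end{theorem}

The next result is part of Kirchberg's characterization of amenable traces \cite[Theorem 3.2]{KPS}.

\begin{theorem}[Kirchberg]\label{t:kirchberg}
Let $\sigma$ be a tracial state on a separable unital C*-algebra $\mathcal C$. If $c\otimes d^{op}\mapsto\sigma(cd)$ is bounded on $\mathcal C\otimes_{min}\mathcal C^{op}$, then the von Neumann algebra generated by the GNS representation of $\sigma$ is embeddable.
\end{theorem}

The \textit{Fuglede--Kadison determinant} is $\Delta(x)=\exp\tau(\log|x|)$. It is multiplicative and satisfies $\Delta(e^x)=|e^{\tau(x)}|$ \cite{FK}. If $L$ is a holomorphic $\M$-valued function, then $\log\Delta(L)$ is plurisubharmonic \cite{Brown}.

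\begin{definition}
Two tuples $(x_1,\dots,x_d)$ and $(x_1',\dots,x_d')$ of self-adjoint elements of tracial algebras are \textit{isospectral} if $t\cdot x=\sum t_ix_i$ and $t\cdot x'$ have the same distribution for every $t\in\bR^d$. A tuple is \textit{matricial} if it is isospectral to a tuple in an embeddable algebra.
\end{definition}

By taking ultraproducts, $x$ is matricial if and only if there is a bounded sequence of tuples of Hermitian matrices $A^{(n)}$ such that the eigenvalue distribution of $t\cdot A^{(n)}$ tends to the distribution of $t\cdot x$ for every $t$. For the same reason, a norm limit of matricial tuples is matricial.

The moments $\tau((t\cdot x)^k)$ are polynomials in $t$, so it suffices to test isospectrality on a non-empty open set of $t$. It also suffices that $\Delta(t_0+t\cdot x)=\Delta(t_0+t\cdot x')$ on a non-empty open set of $(t_0,t)$ where both operators are positive and invertible. Indeed, both determinants are real-analytic on the convex set of all such parameters, and the Taylor expansion of their logarithms at $(1,0)$ gives the moments.

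In Section \ref{s:two} we need two further results. The first is from \cite{HV,LPR} and the second is \cite[Theorem 4.4.2]{Hormander}.

\begin{theorem}[Helton--Vinnikov]\label{t:HV}
Let $Q(z,s,t)$ be a real homogeneous polynomial of degree $n$ with $Q(1,0,0)\neq0$. Suppose that $Q(\cdot,s,t)$ has only real zeros for every $(s,t)\in\bR^2$. Then $Q=Q(1,0,0)\det(z+sA+tB)$ for some real symmetric $n\times n$ matrices $A$ and $B$.
\end{theorem}

\begin{theorem}[H\"ormander]\label{t:hormander}
Let $\phi$ be plurisubharmonic on $\bC^d$, and let $f$ be a $\bar\partial$-closed $(0,1)$-form with $\int|f|^2e^{-\phi}<\infty$. Then there is a function $g$ with $\bar\partial g=f$ and
\[
\int|g|^2e^{-\phi}(1+|\zeta|^2)^{-2}\leq\int|f|^2e^{-\phi}.
\]
\end{theorem}

\section{Pencils of three operators}\label{s:three}

We begin by using a Naimark dilation to store the example of Theorem \ref{t:mip} in one PVM and one projection. The notation of this construction is kept for the rest of the paper.

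\begin{construction}\label{c:basic}
\emph{Suppose that the family in Theorem \ref{t:mip} consists of $n$ PVMs, and number the pairs $(x,a)$ as $i=1,\dots,m$. In $(\N,\tau)=M_n\otimes\N_0$, with matrix units $u_{xy}\in M_n$, put
\[
E_i=u_{xx}\otimes P_{x,a},\qquad Y=\frac1n\sum_{x,y}u_{xy}\otimes1,\qquad X=\sum_{i=1}^m iE_i .
\]
Then $\{E_i\}$ is a PVM and $Y$ is a projection. Writing $P_i=P_{x,a}$ and $c_{ij}=\tau(E_iYE_jY)$, we have
\[
\tau(E_i)=n^{-1}\tau_0(P_i),\qquad \tau(E_iY)=n^{-2}\tau_0(P_i),\qquad c_{ij}=n^{-3}\tau_0(P_iP_j).
\]}
\end{construction}

\begin{lemma}\label{l:data}
Suppose that $(X',Y')$ is a pair in a tracial algebra $(\N',\tau')$ which is isospectral to $(X,Y)$. Then $Y'$ is a projection, and $X'=\sum iE_i'$ for a PVM with $\tau'(E_i')=\tau(E_i)$ and $\tau'(E_i'Y')=\tau(E_iY)$. If moreover the numbers $c'_{ij}=\tau'(E_i'Y'E_j'Y')$ equal $c_{ij}$ for all $i,j$, then $\N'$ is not embeddable.
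\end{lemma}

\begin{proof}
The distributions of $X'$ and $Y'$ give the first assertions. The numbers $\tau(E_iY)$ are determined by the moments $\tau(X^kY)$, and $(k+1)\tau(X^kY)$ is the coefficient of $\eps$ in $\tau((X+\eps Y)^{k+1})$.

Now suppose that $c'=c$. Then
\[
\|E_i'Y'E_i'-n^{-1}E_i'\|_2^2=c_{ii}-2n^{-1}\tau(E_iY)+n^{-2}\tau(E_i)=0 .
\]
Hence $P_i'=nY'E_i'Y'$ is a projection in $Y'\N'Y'$. This corner has normalized trace $n\tau'$, and $n\tau'(P_i'P_j')=n^3c_{ij}=\tau_0(P_iP_j)$. For fixed $x$, the projections $P'_{x,a}$ are therefore orthogonal and their traces add up to one. So they are PVMs with the second moments of Theorem \ref{t:mip}.
\end{proof}

A pencil sees the numbers $c_{ij}$ through second-order perturbation. If $D=\sum d_iE_i$ with $d_i\in\bR$, then for large real $z$ the coefficient of $\eps^2$ in $\tau(\log(z-D-\eps Y))$ is $-\frac12$ times
\begin{equation}\label{e:second}
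\tau\big((z-D)^{-1}Y(z-D)^{-1}Y\big)=\sum_{i,j}\frac{c_{ij}}{(z-d_i)(z-d_j)}.
\end{equation}
This rational function is thus unchanged when $(D,Y)$ is replaced by an isospectral pair.

\begin{proposition}\label{p:triple}
The triple $(X,X^2,Y)$ is not matricial.
\end{proposition}

\begin{proof}
Let $(X',Z',Y')$ be an isospectral triple in $\N'$. The coefficient of $s^2t$ in $\tau'((sX'+tZ')^3)$ is $3\tau'(X'^2Z')$. Hence
\[
\|Z'-X'^2\|_2^2=\tau'(Z'^2)-2\tau'(X'^2Z')+\tau'(X'^4)
\]
has the same value as in $\N$, and $Z'=X'^2$.

Fix $i$ and $j$, and let $D=(X-i)(X-j)$ and $D'=(X'-i)(X'-j)$. The pairs $(D,Y)$ and $(D',Y')$ are isospectral. The coefficient of $z^{-2}$ in the partial fraction expansion of \eqref{e:second} is $c_{ii}$ if $i=j$, and is $c_{ii}+2c_{ij}+c_{jj}$ otherwise. Therefore $c'=c$, and $\N'$ is not embeddable by Lemma \ref{l:data}.
\end{proof}

To pass to projections, we hide an arbitrary triple in the anticommutators of three perturbed Pauli matrices.

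\begin{theorem}\label{t:three}
There are three projections in a II$_1$ factor which do not form a matricial triple.
\end{theorem}

\begin{proof}
Let $(y_1,y_2,y_3)=(X,X^2,Y)$, and let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices. Read indices modulo $3$. For $\eps>0$ define self-adjoint unitaries in $M_2\otimes\N$ by
\[
A_j=\sigma_j\otimes\cos(\eps y_{j+2})+\sigma_{j+1}\otimes\sin(\eps y_{j+2}).
\]
Put $W_j=A_{j+1}A_{j+2}+A_{j+2}A_{j+1}$. Then $W_j=2\eps(1\otimes y_j)+O(\eps^2)$ in norm. For any three self-adjoint unitaries, with $W_j$ defined in this way,
\begin{equation}\label{e:square}
(t\cdot A)^2=|t|^2+t_2t_3W_1+t_3t_1W_2+t_1t_2W_3 .
\end{equation}

Suppose that $A$ is isospectral to a triple $A'$ in an embeddable algebra. Then the $A_j'$ are self-adjoint unitaries. The vectors $(t_2t_3,t_3t_1,t_1t_2)$ cover the open positive octant, so \eqref{e:square} shows that $W$ and $W'$ are isospectral. Thus $W/2\eps$ is matricial. If this happened for every $\eps>0$, then the norm limit $1\otimes y$ would be matricial, contrary to Proposition \ref{p:triple}.

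So $A$ is not matricial for some $\eps$, and neither are the projections $(1+A_j)/2$. Finally, every tracial algebra has a trace-preserving embedding into a II$_1$ factor.
\end{proof}

\section{Pencils of two operators}\label{s:two}

In this section we show that three operators are necessary. The idea is to approximate the Fuglede--Kadison determinant of a pencil by polynomials to which Theorem \ref{t:HV} applies. Approximating a plurisubharmonic function by logarithms of polynomials, while controlling their zeros through $L^2$ estimates, is a method of Duval and Sibony \cite{DS}; see also Guedj \cite{Guedj}. The additional difficulty here is that the zeros must be exactly real.

Fix self-adjoint elements $x,y$ of a tracial algebra, and let $S^1$ be the unit circle of $\bR^2$. For $\omega\in S^1$, let $\mu_\omega$ be the distribution of $\omega_1x+\omega_2y$. Given $\eta>0$, put
\[
\Omega=\Big\{\lambda\in\bC:\Big|\lambda-\frac{i}{2\eta}\Big|\le\frac1{2\eta}\Big\},\qquad K=\{\lambda\omega:\lambda\in\Omega,\ \omega\in S^1\}\subseteq\bC^2 .
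\]
Since $-\Omega$ is the complex conjugate of $\Omega$, the compact set $K$ is invariant under conjugation. It consists of $0$ and the points $\omega/z$ with $\omega\in S^1$ and $|\Im z|\geq\eta$.

\begin{lemma}\label{l:hull}
The set $K$ is polynomially convex.
\end{lemma}

\begin{proof}
Use the coordinates $\alpha=\zeta_1+i\zeta_2$ and $\beta=\zeta_1-i\zeta_2$. Then $K$ consists of the points $(\alpha,\beta)=(\lambda e^{i\theta},\lambda e^{-i\theta})$ with $\lambda\in\Omega$ and $\theta\in\bR$. Squaring maps $\Omega$ homeomorphically onto a closed cardioid $\Gamma$, which has connected complement.

Let $(\alpha,\beta)$ lie in the polynomial hull of $K$. Then $\alpha\beta\in\Gamma$, so $\alpha\beta=\lambda^2$ for a unique $\lambda\in\Omega$. For $\delta>0$, the function $\lambda^2\mapsto(\lambda+i\delta)^{-1}$ is a uniform limit of polynomials on $\Gamma$, by Mergelyan's theorem. The inequality $|\alpha/(\lambda+i\delta)|\le1$ holds on $K$, so it holds on the hull. Letting $\delta\to0$ gives $|\alpha|\le|\lambda|$, and likewise $|\beta|\le|\lambda|$. Since $\alpha\beta=\lambda^2$, the point belongs to $K$.
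\end{proof}

Let $L(\zeta)=1+\zeta_1x+\zeta_2y$. A point $\lambda\in\Omega$ is either zero or non-real. Hence the spectrum of $L(\zeta)$ misses $(-\infty,0]$ for $\zeta\in K$, and therefore for $\zeta$ in an open set $U\supseteq K$. On $U$ the principal logarithm defines a zero-free holomorphic function
\[
h(\zeta)=\exp\tau(\log L(\zeta)),\qquad |h|=\Delta(L).
\]

\begin{lemma}\label{l:poly}
There are polynomials $P_r$ on $\bC^2$, with real coefficients and of degree at most $(1+\eta)r$, such that $P_r/h^r\to1$ uniformly on $K$ as $r\to\infty$.
\end{lemma}

\begin{proof}
Choose $\chi\in C_c^\infty(U)$ equal to $1$ near $K$. By Lemma \ref{l:hull} and compactness, there are finitely many polynomials $q_j$ such that $|q_j|<1$ on $K$ and $\max_j|q_j|>2$ on the support of $\bar\partial\chi$. Let $d$ be their largest degree, and put
\[
u=\log\Delta(L),\qquad v=d^{-1}\log\max(1,\max_j|q_j|).
\]
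Both functions are plurisubharmonic on $\bC^2$ and bounded above by $\log^+|\zeta|$ plus a constant. Moreover, $v=0$ near $K$, and $v\geq c>0$ on the support of $\bar\partial\chi$.

Apply Theorem \ref{t:hormander} with $\phi=2r(u+\eta v)$ and $f=h^r\bar\partial\chi$. Since $|h|=e^u$ on $U$, we get $g_r$ with $\bar\partial g_r=h^r\bar\partial\chi$ and
\begin{equation}\label{e:L2}
\int|g_r|^2e^{-\phi}(1+|\zeta|^2)^{-2}\le Ce^{-2r\eta c},
\end{equation}
where $C$ does not depend on $r$. The function $P_r=\chi h^r-g_r$ is entire, and
\[
\int|P_r|^2(1+|\zeta|^2)^{-(1+\eta)r-2}<\infty .
\]
Monomials are orthogonal on spheres, so $P_r$ is a polynomial of degree less than $(1+\eta)r$.

On a fixed neighborhood of $K$ we have $e^{-\phi}=|h|^{-2r}$ and $g_r/h^r=1-P_r/h^r$. By \eqref{e:L2}, these holomorphic functions tend to zero in $L^2$ of that neighborhood, and hence uniformly on $K$. Finally, $h(\bar\zeta)=\overline{h(\zeta)}$ on $K$. So we may replace the coefficients of $P_r$ by their real parts.
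\end{proof}

\begin{theorem}\label{t:two}
Every pair $(x,y)$ of self-adjoint elements of a tracial algebra is matricial. More precisely, there are uniformly bounded real symmetric matrices $A_n,B_n$ such that, for all $s,t\in\bR$, the eigenvalue distribution of $sA_n+tB_n$ converges weakly to the distribution of $sx+ty$.
\end{theorem}

\begin{proof}
Fix $\eta>0$, take $P_r$ from Lemma \ref{l:poly}, and let $n=\lceil(1+\eta)r\rceil$. For $\omega\in\bR^2$ put $H_r(z,\omega)=z^nP_r(\omega/z)$. This is a real homogeneous polynomial of degree $n$, in which the coefficient of $z^n$ is $P_r(0)\to1$. Uniformly for $\omega\in S^1$ and $|\Im z|\geq\eta$,
\begin{equation}\label{e:asym}
|H_r(z,\omega)|=(1+o(1))\,|z|^{n-r}\exp\Big(r\int\log|z+\xi|\,d\mu_\omega(\xi)\Big).
\end{equation}
In particular, for large $r$ and every $\omega\in S^1$, the zeros of $H_r(\cdot,\omega)$ lie in the strip $|\Im z|<\eta$.

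We move the zeros onto the real line by the Hermite--Biehler argument. Define
\[
Q_r(z,\omega)=H_r(z+i\eta|\omega|,\omega)+H_r(z-i\eta|\omega|,\omega).
\]
Only even powers of $i\eta|\omega|$ survive in this sum. So $Q_r$ is a real homogeneous polynomial of degree $n$, with $Q_r(1,0)=2P_r(0)\neq0$. Let $\omega\in S^1$ and $\Im z>0$. For each zero $\rho$ of $H_r(\cdot,\omega)$, the point $\rho-i\eta$ lies in the lower half-plane, and so $|z+i\eta-\rho|>|z-i\eta-\bar\rho|$. The zeros are invariant under conjugation, and therefore
\[
|H_r(z+i\eta,\omega)|>|H_r(z-i\eta,\omega)|.
\]
Thus $Q_r(\cdot,\omega)$ has no zeros in the upper half-plane, and hence has only real zeros. By homogeneity this holds for all $\omega\in\bR^2$. Theorem \ref{t:HV} gives real symmetric $n\times n$ matrices $A,B$, depending on $r$ and $\eta$, with
\[
Q_r(z,\omega)=2P_r(0)\det(z+\omega_1A+\omega_2B).
\]

Let $\omega\in S^1$ and $\Im z>2\eta$. By \eqref{e:asym}, the second summand of $Q_r$ is exponentially smaller than the first. Put $\nu_\omega=(\mu_\omega+\eta\delta_0)/(1+\eta)$. As $r\to\infty$ we obtain, locally uniformly in $z$,
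\[
\frac1n\log|\det(z+\omega_1A+\omega_2B)|\longrightarrow\int\log|z+i\eta+\xi|\,d\nu_\omega(\xi).
\]
We may differentiate these harmonic functions, so the corresponding Stieltjes transforms converge. It follows that the eigenvalue distribution of $\omega_1A+\omega_2B$ converges weakly to the convolution of $\nu_\omega$ with the Cauchy distribution of width $\eta$. As $\eta\to0$, this convolution tends weakly to $\mu_\omega$.

A diagonal argument now gives a sequence of pairs $(A_n,B_n)$, of growing size, with the required convergence for all $\omega$ in a countable dense subset of $S^1$ containing the two coordinate vectors. Fix $R>\max(\|x\|,\|y\|)$, and replace by zero the eigenvalues of $A_n$ and $B_n$ that lie outside $[-R,R]$. This changes the matrices by perturbations whose normalized rank tends to zero, so it changes none of the limits. The matrices are now uniformly bounded, and the convergence extends to all $\omega$ by continuity.
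\end{proof}

\begin{remark}
\emph{Theorem \ref{t:two} shows in particular that the distributions of $x$, $y$ and $x+y$ are limits of those of matrices $A$, $B$ and $A+B$. They therefore satisfy Horn's inequalities, which recovers the theorem of \cite{BCDLT}. The new feature is that one sequence of matrices works in all directions at once.}
\end{remark}

\section{Pencils of projection-valued measures}\label{s:pvm}

We next decide for which scenarios every family of PVMs is matricial. For two PVMs, the pencil is equivalent to a smaller pencil in a corner.

\begin{lemma}\label{l:corner}
Let $\{p_i\}_{i\le k}$ and $\{e_j\}_{j\le l}$ be PVMs in $\M$, and suppose that $p=1-p_k\ne0$. Let $\{p_i'\}$ and $\{e_j'\}$ be PVMs in $\M'$ with $\tau'(p_i')=\tau(p_i)$ and $\tau'(e_j')=\tau(e_j)$, and put $p'=1-p_k'$. Then the two families are isospectral if and only if the tuple
\[
(p_1,\dots,p_{k-1},\,pe_1p,\dots,pe_lp)
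\]
in $p\M p$ is isospectral to the corresponding tuple in $p'\M'p'$.
\end{lemma}

\begin{proof}
Let $S=\sum_{i<k}s_ip_i$ and $T=\sum_jt_je_j$, with all $s_i,t_j>0$. We have $\Delta(T+S)=\Delta(T)\Delta(1+S^{1/2}T^{-1}S^{1/2})$. The last operator is the identity on $1-p$. On $p$ it equals $S^{1/2}(S^{-1}+pT^{-1}p)S^{1/2}$, where $S$ is inverted in $p\M p$. Hence
\[
\log\Delta(T+S)=\sum_j\tau(e_j)\log t_j+\sum_{i<k}\tau(p_i)\log s_i+\tau(p)\log\Delta_{p\M p}\Big(\sum_{i<k}s_i^{-1}p_i+\sum_jt_j^{-1}pe_jp\Big).
\]
The same formula holds in $\M'$. On each side the coefficients range over an open set, so the determinant criterion of Section \ref{s:prelim} applies.
\end{proof}

Recall that every POVM $\{F_j\}_{j\le l}$ in $\N$ has a dilation in $\M=M_l\otimes\N$. Let $e_j=u_{jj}\otimes1$, $w=\sum_ju_{j1}\otimes F_j^{1/2}$ and $p=ww^*$. Then $w$ identifies $\N$ with $p\M p$ in such a way that $pe_jp=F_j$.

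We say that a scenario \textit{contains} another if it arises from it by adding measurements and outcomes. Every scenario other than $(k)$ and $(2,2)$ contains $(2,2,2)$ or $(2,3)$. Every scenario other than $(k)$, $(2,2)$ and $(2,3)$ contains $(2,2,2)$, $(2,4)$ or $(3,3)$.

\begin{theorem}\label{t:pvm}
Every family of PVMs of type $\ba$ in a tracial algebra is matricial if and only if $\ba$ is $(k)$ for some $k$, or $(2,2)$, or $(2,3)$.
\end{theorem}

\begin{proof}
A non-matricial family stays non-matricial when we add zero outcomes or trivial PVMs. So for necessity it suffices to treat three scenarios. The scenario $(2,2,2)$ is Theorem \ref{t:three}.

For $(2,4)$, complete $X/4m$, $X^2/4m^2$ and $Y/4$ to a POVM with four outcomes. Dilate it, and take the PVMs $\{p,1-p\}$ and $\{e_j\}$. For $(3,3)$, complete $X/4m$ and $X^2/4m^2$ to a POVM with three outcomes. Dilate it, regard $Y$ as a projection in $p\M p$, and take the PVMs $\{Y,p-Y,1-p\}$ and $\{e_j\}$. In both cases the tuple of Lemma \ref{l:corner} contains non-zero multiples of $X$, $X^2$ and $Y$. A family isospectral to a family of PVMs consists of PVMs with the same traces. So Lemma \ref{l:corner} and Proposition \ref{p:triple} show that neither family is matricial.

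Conversely, a family of type $(k)$ or $(2,2)$ generates a type I algebra. Let $\{p,1-p\}$ and $\{e_1,e_2,e_3\}$ be PVMs in $\M$, where we may assume that $p\neq0$, and put $F_j=pe_jp$. Choose a projection $q$ in $\M'=\mathcal R^\omega$ with $\tau'(q)=\tau(p)$. By Theorem \ref{t:two}, there is a pair $(F_1',F_2')$ in $q\M'q$ isospectral to the pair $(F_1,F_2)$ in $p\M p$. Put $F_3'=q-F_1'-F_2'$. Each $F_j'$ has the distribution of $F_j$. Hence $F_j'\geq0$, and its support projection has trace at most $\tau(e_j)$.

Choose a PVM $\{e_j'\}$ in $\M'$ with $\tau'(e_j')=\tau(e_j)$. Since $\M'$ is a factor, there are partial isometries $w_j$ from the support of $F_j'$ into $e_j'$. Then $w=\sum_jw_j(F_j')^{1/2}$ satisfies $w^*w=q$ and $w^*e_j'w=F_j'$. With $p'=ww^*$, Lemma \ref{l:corner} shows that $\{p',1-p'\}$ and $\{e_j'\}$ form a family isospectral to the given one.
\end{proof}

\section{Applications to correlations and tensor products}\label{s:app}

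We now return to Tsirelson's problem. We first show that Bob can certify the whole pencil of Alice's measurements with binary measurements of his own. In the one scenario where this is not enough, we show that a third outcome gives him the missing information.

\subsection{From correlations to pencils}

The first part of the following proof is the standard argument for synchronous correlations \cite{PSSTW,KPS}.

\begin{proposition}\label{p:reduce}
Let $k\geq2$, and suppose that $C^{sc}(\ba,k^N)\subseteq C_{qa}(\ba,k^N)$ for every $N$. Let $\{E_{x,a}\}$ be PVMs of type $\ba$ in $(\M,\tau)$. Then there are PVMs $\{E'_{x,a}\}$ in an embeddable algebra $(\M',\tau')$ with the following properties.
\begin{enumerate}
\item For each PVM $\{F_b\}_{b\le k}$ in $\M$, there is a POVM $\{F_b'\}_{b\le k}$ in $\M'$ such that $\tau'(E'_{x,a}F_b')=\tau(E_{x,a}F_b)$ for all $x,a,b$.
\item The families $\{E_{x,a}\}$ and $\{E'_{x,a}\}$ are isospectral.
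\end{enumerate}
\end{proposition}

\begin{proof}
Give Bob a finite list of $k$-outcome PVMs in $\M$ which includes $\{E_{x,a},1-E_{x,a},0,\dots,0\}$ for every $(x,a)$. The resulting corner comes from a state on $\A_\ba\otimes_{min}\A_{k^N}$. Let $\psi$ be its GNS vector. Let $\hat E_{x,a}$ be Alice's projections, and let $\hat G_{x,a}$ be Bob's projections corresponding to $E_{x,a}$. The correlation gives $\|(\hat E_{x,a}-\hat G_{x,a})\psi\|^2=0$. So a word in the $\hat E_{x,a}$ acts on $\psi$ as the reversed word in the $\hat G_{x,a}$.

Let $\mathcal C$ be the universal unital C*-algebra generated by one projection for each $(x,a)$. Map $\mathcal C$ into $\A_\ba$ and $\mathcal C^{op}$ into $\A_{k^N}$ using these two families. The state pulls back to a state $c\otimes d^{op}\mapsto\sigma(cd)$ on $\mathcal C\otimes_{min}\mathcal C^{op}$, where $\sigma$ is a trace. By Theorem \ref{t:kirchberg}, Alice's projections generate an embeddable tracial algebra $\M_0$ on the subspace $\overline{\A_\ba\psi}=L^2(\M_0)$. Their second moments are
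\[
\langle\hat E_{x,a}\hat G_{x',a'}\psi,\psi\rangle=\tau(E_{x,a}E_{x',a'}).
\]
The compressions of Bob's PVMs to $L^2(\M_0)$ commute with $\M_0$. They are therefore right multiplications by POVMs in $\M_0$, and (1) holds for the chosen list. An ultraproduct over the directed set of finite lists gives $\M'$ satisfying (1), with the same second moments.

To prove (2), let $\ell$ be a real linear combination of the $E_{x,a}$, and let $\ell'$ be the same combination of the $E'_{x,a}$. Given $s\in\bR$, let $F$ be the spectral projection of $\ell$ for $[s,\infty)$. By (1), there is a positive contraction $F'$ with
\[
\tau(|\ell-s|)=\tau((\ell-s)(2F-1))=\tau'((\ell'-s)(2F'-1))\le\tau'(|\ell'-s|).
\]
Take $R>\max(\|\ell\|,\|\ell'\|)$. The integrals of the two ends over $s\in[-R,R]$ are $\tau(\ell^2)+R^2$ and $\tau'(\ell'^2)+R^2$, and these are equal. So equality holds for every such $s$. Differentiating twice in $s$ shows that $\ell$ and $\ell'$ have the same distribution.
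\end{proof}

\subsection{Measurements with three outcomes}

Let $\{E_i\}_{i\le m}$ be a PVM and let $Y$ be a projection in any tracial algebra. Put $X=\sum iE_i$ and $c_{ij}=\tau(E_iYE_jY)$. For integers $0\le a<b\le m$, let $I=\{a+1,\dots,b\}$ and $E_I=\sum_{i\in I}E_i$. Define
\[
D_-=a+\tfrac12-X,\qquad D_0=0,\qquad D_+=X-b-\tfrac12,
\]
and let $\ell_\pm=D_\pm$ and $\ell_0=\eps Y$.

\begin{lemma}\label{l:ternary}
The maximum of $\sum_\gamma\tau(F_\gamma\ell_\gamma)$ over POVMs $\{F_-,F_0,F_+\}$ is
\[
\tau(\max(D_-,D_0,D_+))+\eps\,\tau(E_IY)+\eps^2\sum_{i\in I,\ j\notin I}\frac{c_{ij}}{|i-j|}+O(\eps^3)
\]
as $\eps\to0$. The same expansion holds for the supremum over PVMs.
\end{lemma}

\begin{proof}
Let $G_-=\sum_{i\le a}E_i$, $G_0=E_I$ and $G_+=\sum_{i>b}E_i$. On $G_\gamma$, the operator $D_\gamma$ exceeds each of the other two by at least $\frac12$. Put
\[
V=\sum_{i\in I,\ j\notin I}\frac{E_jYE_i-E_iYE_j}{|i-j|},\qquad \tilde\ell_\gamma=e^{-\eps V}\ell_\gamma e^{\eps V}.
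\]
Then $V^*=-V$. For $i\in I$ and $j$ in the block of $G_\pm$, we have
\[
E_i[D_0-D_\pm,V]E_j=|i-j|\,E_iVE_j=-E_iYE_j .
\]
Also $G_-VG_+=0$. It follows that
\begin{equation}\label{e:stationary}
G_\gamma(\tilde\ell_\gamma-\tilde\ell_{\gamma'})G_{\gamma'}=O(\eps^2)\qquad(\gamma\neq\gamma').
\end{equation}

Let $Z=\frac12\sum_\gamma(G_\gamma\tilde\ell_\gamma+\tilde\ell_\gamma G_\gamma)$. Consider $Z-\tilde\ell_\gamma$ as a block matrix with respect to $G_\gamma$ and $1-G_\gamma$. Its first diagonal block is zero. Its off-diagonal blocks are $O(\eps^2)$ by \eqref{e:stationary}. Its second diagonal block is at least $\frac14$ for small $\eps$. Hence $Z\geq\tilde\ell_\gamma-O(\eps^4)$ for each $\gamma$, and no POVM has value greater than $\tau(Z)+O(\eps^4)$. On the other hand, the PVM $\{e^{\eps V}G_\gamma e^{-\eps V}\}$ has value exactly $\tau(Z)=\sum_\gamma\tau(G_\gamma\tilde\ell_\gamma)$.

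It remains to expand $\tau(Z)$. The terms of order zero and one are as stated, since $\tau(G_\gamma[D_\gamma,V])=0$. Let $\kappa=\sum_{i\in I,\,j\notin I}c_{ij}/|i-j|$. The coefficient of $\eps^2$ is
\[
\tau(G_0[Y,V])+\tfrac12\sum_{\gamma=\pm}\tau\big(G_\gamma[[D_\gamma,V],V]\big)=2\kappa-\kappa . \qedhere
\]
\end{proof}

\begin{proposition}\label{p:prism}
There is an integer $N$ such that $C^{sc}((2,3),3^N)\not\subseteq C_{qa}((2,3),3^N)$.
\end{proposition}

\begin{proof}
Suppose not. Take $X,Y\in\N$ from Construction \ref{c:basic}, and dilate the POVM
\[
\{X/3m,\ Y/3,\ 1-X/3m-Y/3\}.
\]
This gives PVMs $\{p,1-p\}$ and $\{e_1,e_2,e_3\}$ in $\M$, with $p\M p=\N$. Apply Proposition \ref{p:reduce} with $k=3$. In the embeddable algebra $\N'=p'\M'p'$, put $X'=3m\,p'e_1'p'$ and $Y'=3\,p'e_2'p'$. By Lemma \ref{l:corner}, the pair $(X',Y')$ is isospectral to $(X,Y)$. With the notation of Lemma \ref{l:data}, set $\delta_{ij}=c'_{ij}-c_{ij}$. We will show that $\delta=0$, which contradicts that lemma.

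We first collect what isospectrality gives. Comparing the poles of \eqref{e:second} for $D=X$ yields
\begin{equation}\label{e:poles}
\delta_{ii}=0,\qquad\sum_{j\neq i}\frac{\delta_{ij}}{j-i}=0\qquad(1\le i\le m).
\end{equation}
Since $\sum_{i,j}c_{ij}=\tau(Y)$, we also get $\sum_{i<j}\delta_{ij}=0$. Next,
\[
\sum_{i,j}(i-j)^2c_{ij}=2\tau(X^2Y^2)-2\tau(XYXY).
\]
The pencil determines $\tau(X^2Y^2)=\tau(X^2Y)$. It also determines $4\tau(X^2Y^2)+2\tau(XYXY)$, the coefficient of $\eps^2$ in $\tau((X+\eps Y)^4)$. Therefore
\begin{equation}\label{e:moment}
\sum_{i<j}\big((j-i)^2-1\big)\delta_{ij}=0 .
\end{equation}
For $0\le a\le b\le m$ put
\[
U(a,b)=\sum_{i\le a,\ j>b}\frac{\delta_{ij}}{j-i}.
\]
Summing the second identity of \eqref{e:poles} over $i\le a$ gives $U(a,a)=0$, because $\delta$ is symmetric.

We now use Bob's third outcome. Given a PVM $\{F_-,F_0,F_+\}$ in $\N$, apply Proposition \ref{p:reduce}(1) to the PVM $\{F_-+1-p,F_0,F_+\}$ in $\M$. The resulting operators $F_0'$ and $F_+'$ satisfy $\tau'((1-p')F_0')=\tau'((1-p')F_+')=0$, so they lie in $\N'$. Then $\{p'-F_0'-F_+',F_0',F_+'\}$ is a POVM in $\N'$. Its pairings with $1,X',Y'$ equal those of the given PVM with $1,X,Y$.

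Hence the maximum in Lemma \ref{l:ternary} for $(X',Y')$ is at least the supremum over PVMs for $(X,Y)$. The terms of order zero and one agree by Lemma \ref{l:data}. Comparing the terms of order two, we find for $a<b$ that
\[
0\le\sum_{i\in I,\ j\notin I}\frac{\delta_{ij}}{|i-j|}=U(a,a)+U(b,b)-2U(a,b)=-2U(a,b).
\]
On the other hand, by \eqref{e:moment},
\[
\sum_{a<b}(b-a)U(a,b)=\sum_{i<j}\frac{\delta_{ij}}{j-i}\binom{j-i+1}{3}=\frac16\sum_{i<j}\big((j-i)^2-1\big)\delta_{ij}=0 .
\]
So every $U(a,b)$ vanishes. For $i<j$ we conclude that
\[
\frac{\delta_{ij}}{j-i}=U(i,j-1)-U(i-1,j-1)-U(i,j)+U(i-1,j)=0. \qedhere
\]
\end{proof}

\subsection{Tsirelson's problem for a fixed party}

We can now prove our main result.

\begin{theorem}\label{t:main}
There is an integer $N$ such that the following hold for every scenario $\ba$.
\begin{enumerate}
\item If $\ba$ is $(k)$ or $(2,2)$, then $C_{qa}(\ba,\bb)=C_{qc}(\ba,\bb)$ for every $\bb$.
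\item For every other $\ba$, we have $C_{qa}(\ba,3^N)\neq C_{qc}(\ba,3^N)$.
\item If $\ba$ is none of $(k)$, $(2,2)$ and $(2,3)$, then $C_{qa}(\ba,2^N)\neq C_{qc}(\ba,2^N)$.
\end{enumerate}
In \textup{(2)} and \textup{(3)}, the separating correlation can be chosen to be a corner of a synchronous correlation.
\end{theorem}

\begin{proof}
Statement (1) is the well-known consequence of the nuclearity of $\bC^k$ and $\bC^2*_1\bC^2$.

Let $\ba$ be $(2,2,2)$, $(2,4)$ or $(3,3)$. By Theorem \ref{t:pvm}, there is a non-matricial family of type $\ba$. By Proposition \ref{p:reduce}(2), some corner in $C^{sc}(\ba,2^N)$ lies outside $C_{qa}$, for some $N$. Proposition \ref{p:prism} gives such a corner for $\ba=(2,3)$ and ternary measurements.

A corner outside $C_{qa}$ remains so when either party adds zero outcomes or trivial measurements. Indeed, discarding those measurements and merging those outcomes preserves $C_{qa}$. So the largest of the four values of $N$ works for all $\ba$.
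\end{proof}

In particular, among the binary scenarios in which each party has at least three measurements, the two models agree in at most finitely many. The theorem also separates two operator system tensor norms without any matrix amplification.

\begin{corollary}
The following are equivalent for a scenario $\ba$.
\begin{enumerate}
\item For every $\bb$, the norms of $\S_\ba\otimes_{min}\S_\bb$ and $\S_\ba\otimes_c\S_\bb$ agree at the first matrix level.
\item The C*-algebra $\A_\ba$ is nuclear.
\item The scenario $\ba$ is $(k)$ or $(2,2)$.
\end{enumerate}
\end{corollary}

\begin{proof}
Clearly (3) implies (2), and (2) implies (1). If (1) holds, then the two operator systems have the same states, because states are the unital contractive functionals. So (3) follows from Theorem \ref{t:main}.
\end{proof}

Thus the factorization norm of \cite[Section 6.2]{DR} already differs from the minimal norm on $\S_{2^3}\otimes\S_{2^N}$, where the first factor is four-dimensional.

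\subsection{Corners with binary measurements}

We conclude by showing that the exception in Theorem \ref{t:main}(3) is forced for corners.

\begin{theorem}\label{t:corner}
The inclusion $C^{sc}(\ba,2^N)\subseteq C_{qa}(\ba,2^N)$ holds for all $N$ if and only if $\ba$ is $(k)$, $(2,2)$ or $(2,3)$. In these cases every corner is realized in an embeddable algebra.
\end{theorem}

\begin{proof}
Necessity is part of Theorem \ref{t:main}. For sufficiency, note that the corners realized in embeddable algebras form a compact convex set. It is therefore enough to show that a real linear functional takes no larger value at an arbitrary corner than on this set.

Consider a corner given by PVMs $\{E_{x,a}\}$ and $\{F_y,1-F_y\}$. The value of the functional has the form
\[
\tau(\ell_0)+\sum_{y=1}^N\tau(\ell_yF_y)\le\tau(\ell_0)+\sum_{y=1}^N\tau((\ell_y)_+),
\]
where the $\ell_y$ are fixed real linear combinations of the $E_{x,a}$. By Theorem \ref{t:pvm}, there is an isospectral family $\{E'_{x,a}\}$ in an embeddable algebra. Taking $F_y'$ to be the support of $(\ell_y')_+$ attains the right-hand side there.
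\end{proof}

\begin{remark}
\emph{We do not know whether $C_{qa}((2,3),2^N)=C_{qc}((2,3),2^N)$ for all $N$. By Theorem \ref{t:corner}, a counterexample could not be a corner. The integer $N$ in Theorem \ref{t:main} comes from a compactness argument. We do not know its least value, and in particular whether $C_{qa}(2^3,2^3)=C_{qc}(2^3,2^3)$.}
\end{remark}

\end{document}
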